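\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\def\ba{{\bf a}} \def\bk{{\bf k}} \def\bs{{\bf s}} \def\bu{{\bf u}}
\def\bx{{\bf x}} \def\by{{\bf y}} \def\bone{{\bf 1}}
\def\II{{\mathbb I}} \def\NN{{\mathbb N}} \def\ZZ{{\mathbb Z}}
\def\EE{{\mathbb E}} \def\PP{{\mathbb P}} \def\Ff{{\mathcal F}}
\def\rd{\,{\rm d}} \def\eps{\varepsilon}
\def\dist{\operatorname{dist}} \def\tr{\operatorname{tr}}
\def\Ent{\operatorname{Ent}} \def\osc{\operatorname{osc}}
\title{\sffamily B-spline sampling representation and small deviations of L\'evy sheets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For every L\'evy sheet on $[0,1]^d$, $d\ge2$, and every $1<q\le\infty$, we determine the order of the logarithm of the largest probability of an $L_q$-ball of small radius $\eps$. For symmetric sheets the ball may be centered at the origin. For strictly $\alpha$-stable sheets that are not one-sided we obtain
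$-\log\PP(\|X\|_\infty\le\eps)\asymp\eps^{-\alpha}(\log 1/\eps)^{\alpha(d-1/2)}$.
The proofs rest on a B-spline sampling representation, whose coefficients are signed sums of independent increments of the sheet.
\end{abstract}

\section{Introduction}

In this paper we apply B-spline sampling representations to the small deviation problem for random fields with independent increments. We state the results first and then compare them with earlier work.

Throughout, $d\ge2$, $\II=[0,1]$ and $\bone=(1,\dots,1)$. A \emph{L\'evy sheet} with triplet $(b,\sigma^2,\nu)$ is a c\`adl\`ag random field $X$ on $\II^d$ which vanishes on the coordinate hyperplanes and has independent increments over disjoint boxes. The increment over a box $B$ has characteristic function
\[
\theta\mapsto\exp\Big\{|B|\Big(ib\theta-\tfrac12\sigma^2\theta^2+\int(e^{i\theta z}-1-i\theta z1_{|z|\le1})\,\nu({\rm d}z)\Big)\Big\}.
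\]
The small deviation problem asks for the order of $-\log\PP(\|X\|_q\le\eps)$ as $\eps\to0$, where $\|\cdot\|_q$ is the norm of $L_q(\II^d)$. Put
\[
H(\delta):=\frac{\sigma^2}{\delta^2}+\int\min\Big(1,\frac{z^2}{\delta^2}\Big)\nu({\rm d}z),
\qquad
\beta:=\begin{cases}d-1,&1<q<\infty,\\ d-1/2,&q=\infty.\end{cases}
\]
We prove that for every L\'evy sheet
\begin{equation}\label{main}
-\log\,\sup_{g\in L_q}\PP(\|X-g\|_q\le\eps)\ \asymp\ H\Big(\frac{\eps}{(\log H(\eps))^{\beta}}\Big)
\end{equation}
as soon as $H(\eps)$ exceeds a constant. All constants depend only on $d$ and $q$, and no regularity of $\nu$ is assumed. For symmetric $X$ one can take $g=0$.

If $X$ is strictly $\alpha$-stable, $0<\alpha<2$, and $X(\bone)$ takes both signs, we show that
\begin{equation}\label{stable}
-\log\PP(\|X\|_q\le\eps)\ \asymp\ \eps^{-\alpha}(\log1/\eps)^{\alpha\beta},\qquad\eps\to0.
\end{equation}
Skewed sheets are included. In the remaining one-sided case $\|X\|_\infty=|X(\bone)|$, so the problem in the uniform norm is one-dimensional. Thus \eqref{stable} settles the order in the uniform norm for all strictly stable sheets. We also find the small deviations of the $d$-variate Kolmogorov--Smirnov statistic down to a polylogarithmic scale (Corollary \ref{cor:emp}).

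For $d=1$, the order $\eps^{-\alpha}$ for stable processes is classical \cite{Mo}, and general L\'evy processes were treated in \cite{AD}. For $d\ge2$ most work concerns the Brownian sheet. Its $L_2$-asymptotics was found in \cite{Cs}. In the uniform norm, Talagrand \cite{Ta} solved the case $d=2$, and upper and lower estimates for $d\ge3$ were given in \cite{DKLL} and \cite{BLV}. Very recently Bilyk, Neumayer and Ullrich \cite{BNU} proved that the order is $\eps^{-2}(\log1/\eps)^{2d-1}$ for all $d\ge2$. This is the case $\nu=0$, $q=\infty$ of \eqref{main}, and we claim no new result for $\nu=0$. Their proof uses Ehrhard's inequality, which is specific to Gaussian measures.

Symmetric stable sheets were studied by Li and Linde \cite{LL} and by Aurzada, Lifshits and Linde \cite{ALL} through the metric entropy of a generating operator. Lower bounds for that entropy give lower bounds for $-\log\PP$. For symmetric sheets with $1<\alpha<2$, one may therefore expect the lower half of \eqref{stable} to be obtainable from their method together with \cite{BNU}. To our knowledge, the two-sided estimate in the uniform norm was not known for any $\alpha<2$ and $d\ge2$, and no sharp result was available for general L\'evy sheets.

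Our starting point is the paper of Dinh D\~ung \cite{Du}. There a function is expanded in tensor product B-splines whose coefficients are mixed differences of its values. Square function estimates for this expansion then control both the remainder of the Smolyak operator and the test functions needed for lower bounds. We carry this scheme over to L\'evy sheets, using splines of order two, that is, the Faber system. The norm equivalence of \cite{Du} does not apply to paths with jumps, so we replace it by a weighted estimate for a single jump (Lemma \ref{lem:LP}).

Several other ideas are borrowed. Balancing signs along one variable while factorizing in the others is Nikolov's approach to the discrepancy of boxes \cite{Ni}. It is based on Banaszczyk's theorem \cite{Ba}, which we use in the form given in \cite{KRR}. Riesz products as test functions go back to \cite{Ha,Te}; ours are chosen adaptively. A count of overlapping dyadic boxes similar to \eqref{N} appears in \cite{BNU}. The coupling in Lemma \ref{lem:signs} follows Marton \cite{Ma96}.

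Section \ref{sec:rep} contains the representation and the estimates derived from it. In Section \ref{sec:thms} we prove a direct theorem, which bounds small ball probabilities from below, and an inverse theorem, which bounds them from above. The asymptotic orders are deduced in Section \ref{sec:sd}. We write $A\ll B$ if $A\le CB$, and $A\asymp B$ if also $B\ll A$. Unless stated otherwise, constants depend only on $d$ and $q$. We set $1/q+1/q'=1$ and $[n]=\{1,\dots,n\}$.

\section{B-spline sampling representations}\label{sec:rep}

\subsection{The representation and its coefficients}

Dyadic intervals are open on the left and closed on the right, and dyadic boxes are their products. Let $J_{0,0}=(0,1]$ and $h_{0,0}=1$. For $k\ge1$ and $0\le s<2^{k-1}$, let $J_{k,s}=(s2^{1-k},(s+1)2^{1-k}]$. Let $h_{k,s}$ equal $1$ on the left half of $J_{k,s}$, $-1$ on its right half, and $0$ elsewhere. Put
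\[
\varphi_{k,s}(y):=|J_{k,s}|^{-1}\int_0^yh_{k,s}(u)\rd u .
\]
For $k\ge1$ this is a piecewise linear B-spline of height $1/2$. The coefficient functionals are
\[
c_{0,0}(f):=f(1)-f(0),\qquad c_{k,s}(f):=-\Delta^2_{2^{-k}}(f,s2^{1-k}),\quad k\ge1,
\]
where $\Delta_h^2(f,y)=f(y+2h)-2f(y+h)+f(y)$.

For $\bk\in\ZZ_+^{d-1}$ we define $J_{\bk,\bs}$, $h_{\bk,\bs}$, $\varphi_{\bk,\bs}$ and $c_{\bk,\bs}$ as tensor products, and set
\[
q_\bk(f):=\sum_\bs c_{\bk,\bs}(f)\varphi_{\bk,\bs},\qquad R_m(f):=\sum_{|\bk|_1\le m}q_\bk(f).
\]
Thus $R_m$ is the Smolyak operator, and $c_{\bk,\bs}(f)=\int h_{\bk,\bs}\rd f$ is a signed sum of increments of $f$. The $h_{\bk,\bs}$ are orthogonal, $0\le\varphi_{\bk,\bs}\le1_{J_{\bk,\bs}}$, and $2^{-|\bk|_1}\le|J_{\bk,\bs}|\le2^{d-|\bk|_1}$.

In any dimension, let $\chi_\bu$ be the indicator of $\{\by:\by\ge\bu\}$, with the inequality taken coordinatewise. For $\bu\in(0,1]^{d-1}$ let $J_\bk(\bu)$ be the box $J_{\bk,\bs}$ that contains $\bu$.

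\begin{lemma}\label{lem:rep}
If $f$ vanishes on the coordinate hyperplanes, then $f=\sum_{|\bk|_\infty\le K}q_\bk(f)$ on the grid $2^{-K}\ZZ^{d-1}\cap\II^{d-1}$. Moreover, for $\bu\in(0,1]^{d-1}$,
\[
c_{\bk,\bs}(\chi_\bu)=h_{\bk,\bs}(\bu),\qquad|q_\bk(\chi_\bu)|\le1_{J_\bk(\bu)},\qquad\chi_\bu=\sum_\bk q_\bk(\chi_\bu)\quad\text{a.e.}
\]
\end{lemma}

\begin{proof}
In one variable, $\sum_{k\le K}q_k(f)$ is the piecewise linear interpolant of $f$ with mesh $2^{-K}$. For $f=\chi_u$ it coincides with $f$ at a given $y\ne u$ for all large $K$. The formula for the coefficients follows from the definitions. It remains to take tensor products.
\end{proof}

\subsection{Weighted estimates}

A \emph{weight} is a probability density $w$ on $\II^{d-1}$ that is bounded and bounded away from zero. We write $\|\cdot\|_{p,w}$ for the norm of $L_p(w)$, $\langle\cdot,\cdot\rangle_w$ for the inner product of $L_2(w)$, and $\dist_w$ for the distance in $L_1(w)$. A weight is \emph{$m$-regular} if
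\[
w(J):=\int_Jw\le2\max\big(|J|,\,2^{-m/2}|J|^{1/2}\big)\quad\text{for every dyadic box }J.
\]
It is then $m'$-regular for all $m'\le m$. Put $N_l(\bu,\cdot):=\sum_{|\bk|_1=l}1_{J_\bk(\bu)}$.

\begin{lemma}\label{lem:LP}
Let $l\ge m\ge1$, let $w$ be $m$-regular, and let $\bu\in(0,1]^{d-1}$. Then
\begin{gather}
\|N_l(\bu,\cdot)\|_{2,w}^2\ll2^{-(m+l)/2}\,l^{d-2},\label{N}\\
\|\chi_\bu-R_l(\chi_\bu)\|_{2,w}^2\ll2^{-(m+l)/2}\,l^{d-2},\label{rem}\\
\sum_{|\bk|_1=m}\sum_\bs\|\varphi_{\bk,\bs}\|_{2,w}^2\gg m^{d-2}.\label{trace}
\end{gather}
\end{lemma}

\begin{proof}
By regularity, $w(J)\ll2^{-(m+j)/2}$ whenever $j\ge m$ and $|J|\le2^{d-j}$. If $|\bk|_1=|\bk'|_1=l$, then $J_\bk(\bu)\cap J_{\bk'}(\bu)=J_{\max(\bk,\bk')}(\bu)$ and $|\max(\bk,\bk')|_1=l+|\bk-\bk'|_1/2$. So the left side of \eqref{N} is
\[
\ll2^{-(m+l)/2}\sum_{|\bk|_1=l}\sum_{\bk'}2^{-|\bk-\bk'|_1/4}\ll2^{-(m+l)/2}\,l^{d-2}.
\]
By Lemma \ref{lem:rep}, $|\chi_\bu-R_l(\chi_\bu)|\le\sum_{l'>l}N_{l'}(\bu,\cdot)$ a.e. The triangle inequality now gives \eqref{rem}.

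Fix $\bk$ with $|\bk|_1=m$, and $j\in\NN$. Consider the boxes obtained from the $J_{\bk,\bs}$ by shrinking one side to its initial or final part of relative length $2^{-j}$. There are at most $2d\,2^m$ of them, and each has $w$-measure $\ll2^{-m-j/2}$. For a suitable $j=j(d)$ their union has $w$-measure at most $1/2$. Off this union, $\sum_\bs\varphi_{\bk,\bs}^2\ge4^{-jd}$ a.e. Summing over $\bk$ gives \eqref{trace}.
\end{proof}

\subsection{Distances of random sums from subspaces}

Let $G_m:=\sum_{|\bk|_1=m}\sum_\bs g_{\bk,\bs}\varphi_{\bk,\bs}$, with independent standard Gaussian coefficients. Put $D_m:=2^mm^{d-2}$.

\begin{lemma}\label{lem:gauss}
There are $c_0>0$ and $m_0$ such that, for $m\ge m_0$, every $m$-regular weight $w$, and every subspace $V\subset L_1(w)$ with $\dim V\le c_0D_m$,
\[
\EE\dist_w(G_m,V)\ge c_0\,m^{(d-2)/2}.
\]
\end{lemma}

\begin{proof}
Let $G=m^{-(d-2)/2}G_m$, and let $T$ be its covariance operator in $L_2(w)$. The kernel of $T$ lies between $0$ and $m^{2-d}N_m$. By \eqref{N} and \eqref{trace},
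\[
\EE G(\by)^2\le C_1,\qquad\tr T\ge c_1,\qquad\tr T^2\le C_1/D_m.
\]
Expand $G$ in eigenfunctions of $T$. Let $G'$ be the part corresponding to eigenvalues at most $A/D_m$, where $A=2C_1/c_1$. The other eigenvalues have sum at most $c_1/2$. Hence $\EE\|G'\|_{2,w}^2\ge c_1/2$, while $\EE G'(\by)^2\le C_1$ a.e. It follows that
\[
\mu:=\EE\|G'\|_{1,w}=\sqrt{2/\pi}\int(\EE G'^2)^{1/2}w\ \gg\ 1 .
\]
The function $G-G'$ is centered and independent of $G'$. Jensen's inequality therefore gives $\EE\dist_w(G,V)\ge\EE\dist_w(G',V)$.

For fixed $v$, the variable $\|G'-v\|_{1,w}$ is a $\sqrt{A/D_m}$-Lipschitz function of a standard Gaussian vector. Its mean is at least $\mu$, by symmetry. By Gaussian concentration, each of the events $\|G'-v\|_{1,w}\le\mu/2$ and $\|G'\|_{1,w}\ge3\mu/2$ has probability at most $\exp(-\mu^2D_m/(8A))$. The ball of radius $2\mu$ in $V$ has a $\mu/4$-net of at most $17^{\dim V}$ points. Thus
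\[
\PP\big(\dist_w(G',V)<\mu/4\big)\le(17^{\dim V}+1)\exp(-\mu^2D_m/(8A))\le1/2
\]
if $c_0$ is small and $m_0$ is large.
\end{proof}

Let ${\mathcal H}_m$ be the span of the $h_{\bk,\bs}$ with $|\bk|_1\le m$. The next lemma supplies the factors of our test functions.

\begin{lemma}\label{lem:factor}
There are integers $1\le a\le r$, depending only on $d$, with the following property. Let $m\ge m_0$, $\varrho>0$, and let $w$ be $(m+a)$-regular. Suppose that finitely many $\by_i\in(0,1]^{d-1}$ and $\tau_i>0$ satisfy
\begin{equation}\label{design}
\frac\varrho2\|f\|_2^2\le\sum_i\tau_i^2f(\by_i)^2\le6\varrho\|f\|_2^2,\qquad f\in{\mathcal H}_{m+r}.
\end{equation}
Then to each sign vector $\omega=(\omega_i)$ one can assign a function $\psi_\omega$ with $|\psi_\omega|\le1$ and $\psi_{-\omega}=-\psi_\omega$ so that, with $U_i:=\langle\chi_{\by_i},\psi_\omega\rangle_w$ and $\omega$ uniformly distributed:
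\begin{itemize}
\item[\rm(a)] $\psi_\omega$ is orthogonal in $L_2(w)$ to the range of $R_m$ and to the indicators of all dyadic boxes of volume at least $2^{-m}$;
\item[\rm(b)] $\EE\sum_i\tau_i\omega_iU_i\gg(\varrho\,2^{-m}m^{d-2})^{1/2}$;
\item[\rm(c)] $\sum_i\tau_i^2U_i^2\ll\varrho\,2^{-2m}$ for every $\omega$;
\item[\rm(d)] $\sum_i(\EE\,\omega_iU_i)^2\ll2^{-m}m^{d-2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\Gamma^2=\varrho2^{-m}m^{d-2}$ and $\zeta_i=\chi_{\by_i}-R_m(\chi_{\by_i})$. By \eqref{rem}, $\|\zeta_i\|_{2,w}^2\ll2^{-m}m^{d-2}$. Taking $f=1$ in \eqref{design} gives $\sum\tau_i^2\le6\varrho$. So the operator $S=\sum\tau_i^2\langle\cdot,\zeta_i\rangle_w\zeta_i$ has trace $\ll\Gamma^2$.

Let $V$ be spanned by the functions listed in (a) and by the eigenfunctions of $S$ with eigenvalues greater than $\Gamma^2/D_m$. Then $\dim V\le C_2D_m$, where $C_2$ does not depend on $a$ or $r$. Fix $a\ge1$ with $c_02^a\ge C_2$. Consider the seminorm
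\[
\Phi(\xi):=\dist_w\Big(\sum_i\tau_i\xi_i\zeta_i,\,V\Big).
\]
The Hahn--Banach theorem gives $\psi_\omega$ orthogonal to $V$ with $|\psi_\omega|\le1$ and $\sum\tau_i\omega_i\langle\zeta_i,\psi_\omega\rangle_w=\Phi(\omega)$. We can choose it odd in $\omega$. Then (a) holds, and hence $U_i=\langle\zeta_i,\psi_\omega\rangle_w$. The sum in (c) equals $\langle S\psi_\omega,\psi_\omega\rangle_w\le\Gamma^2/D_m=\varrho2^{-2m}$. Property (d) follows from the bound on $\|\zeta_i\|_{2,w}$ and Bessel's inequality $\sum_i\|\EE\,\omega_i\psi_\omega\|_{2,w}^2\le1$.

For (b) we must show that $\EE\Phi(\omega)\gg\Gamma$. Let $g=(g_i)$ be a standard Gaussian vector. By Lemma \ref{lem:rep}, the function
\[
F:=\sum_i\tau_ig_i(R_{m+r}-R_m)(\chi_{\by_i})
\]
has B-spline coefficients $\sum_i\tau_ig_ih_{\bk,\bs}(\by_i)$, $m<|\bk|_1\le m+r$. By \eqref{design}, their covariance matrix dominates the diagonal matrix with entries $\varrho|J_{\bk,\bs}|/2$. So $F$ has the law of $(\varrho2^{-m-a-1})^{1/2}G_{m+a}$ plus an independent centered term. Jensen's inequality and Lemma \ref{lem:gauss} give $\EE\dist_w(F,V)\ge3c_2\Gamma$, with $c_2>0$ independent of $r$. By \eqref{rem},
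\[
\EE\Big\|\sum_i\tau_ig_i\zeta_i-F\Big\|_{1,w}\ll(1+r)^{(d-2)/2}2^{-r/4}\,\Gamma .
\]
Fix $r\ge a$ so large that the left side is at most $c_2\Gamma$. Then $\EE\Phi(g)\ge2c_2\Gamma$.

Finally, split each $g_i$ at the level $|g_i|=A$. The contraction principle yields
\[
\EE\Phi(g)\le A\,\EE\Phi(\omega)+\big(\EE g_1^21_{|g_1|>A}\cdot\tr S\big)^{1/2}.
\]
For a large constant $A$ the last term is at most $c_2\Gamma$. This proves (b).
\end{proof}

For fixed $w$ and $(\psi_\omega)$, the left sides of (b)--(d) are continuous in $(\tau_i,\by_i)$. After adjusting the constants, we may thus take $(\psi_\omega)$ constant on the cells of a countable Borel partition of the admissible data. With this choice the constructions below are measurable.

\section{Direct and inverse theorems on small balls}\label{sec:thms}

\subsection{Auxiliary inequalities}

Let $\|\xi\|_{\rm sg}:=\inf\{t>0:\EE\exp(\xi^2/t^2)\le2\}$ be the subgaussian norm. The first lemma is due to Kulkarni, Reis and Rothvoss \cite{KRR}.

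\begin{lemma}\label{lem:KRR}
For any vectors $u_1,\dots,u_n$ of Euclidean norm at most $1$ there are random signs $\eta_1,\dots,\eta_n$ such that $\|\sum_{i\le p}\eta_i\langle u_i,x\rangle\|_{\rm sg}\le C|x|$ for all $p\le n$ and all vectors $x$. The constant $C$ is absolute.
\end{lemma}

The next one is the matrix Chernoff inequality \cite{Tr}.

\begin{lemma}\label{lem:chernoff}
Let $A_i$ be independent positive semidefinite $N\times N$ matrices of norm at most $R$, with $\sum\EE A_i=\mu\,{\rm Id}$. Then the spectrum of $\sum A_i$ lies in $[\mu/2,2\mu]$ with probability at least $1-2Ne^{-\mu/(8R)}$.
\end{lemma}

We denote relative entropy by $\Ent$. For Marton's inequality below, see \cite{Ma86} and \cite[Chapter 8]{BLM}.

\begin{lemma}\label{lem:marton}
Let $P$ be a product of $n$ probability measures on Polish spaces, and let $Q$ be another probability measure on the product. There is a coupling of $P$ and $Q$ in which the expected number of differing coordinates is at most $(n\Ent(Q|P)/2)^{1/2}$.
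\end{lemma}

\begin{lemma}\label{lem:max}
Let $Z$ be a centered L\'evy sheet with at most $d$ parameters whose L\'evy measure is supported in $[-1,1]$. If $\varsigma^2:=\EE Z(\bone)^2\le1$, then $\EE\exp(\sup|Z|)\le1+C\varsigma$.
\end{lemma}

\begin{proof}
Cairoli's maximal inequality \cite{Kh} gives $\EE\sup|Z|^p\le4^d\,\EE|Z(\bone)|^p$ for $p\ge2$. The L\'evy--Khintchine formula gives $\EE e^{\pm2Z(\bone)}\le e^5$. Hence $\EE\sup|Z|^2\ll\varsigma^2$ and $\EE\exp(2\sup|Z|)\ll1$. Now use $e^x-1\le xe^x$ and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Direct theorem}

Put $\Pi(\bx):=x_1\cdots x_d$ and $b_\delta:=b+\int z(1_{|z|\le\delta}-1_{|z|\le1})\,\nu({\rm d}z)$.

\begin{theorem}\label{thm:direct}
Let $1<q\le\infty$. For every L\'evy sheet and every $\delta>0$ with $H(\delta)\ge2$,
\[
\PP\big(\|X-b_\delta\Pi\|_q\le C\delta(\log H(\delta))^\beta\big)\ge e^{-CH(\delta)}.
\]
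\end{theorem}

\begin{proof}
By scaling, let $\delta=1$. With probability at least $e^{-H(1)}$ there are no jumps larger than $1$ in absolute value, independently of the rest of the sheet. So we may assume that $X$ is centered, $\nu$ is supported in $[-1,1]$, and $\varsigma^2:=\EE X(\bone)^2$ does not exceed the original $H(1)$. Lemma \ref{lem:max} covers the case $\varsigma^2\le1$. Otherwise put $n=\lceil\varsigma^2\rceil\ge2$. It suffices to prove
\begin{equation}\label{goal}
\PP\big(\|X\|_q\le C(\log n)^\beta\big)\ge e^{-Cn}.
\end{equation}

Write $\bx=(t,\by)$ and $Y(t,\by)=X(t/n,\by)$. Then $X$ is a concatenation of independent copies $Y_1,\dots,Y_n$ of $Y$:
\[
X\Big(\frac{p-1+t}n,\by\Big)=\sum_{i<p}Y_i(1,\by)+Y_p(t,\by),\qquad p\in[n],\ t\in\II.
\]
Choose $m$ with $n\le2^m<2n$, and put $K=4m$ and $L=(K+1)^{d-1}$. Consider the Euclidean vectors
\[
v(Y)=\big(c_{\bk,\bs}(Y(1,\cdot))\big)_{|\bk|_\infty\le K,\,\bs},\qquad
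\varphi(\by)=\big(\varphi_{\bk,\bs}(\by)\big)_{|\bk|_\infty\le K,\,\bs}.
\]
We have $\EE|v(Y)|^2\le\sum|J_{\bk,\bs}|=L$ and $|\varphi(\by)|^2\le L$. By Lemma \ref{lem:rep}, $Y(1,\by)=\langle v(Y),\varphi(\by)\rangle$ on the grid of mesh $2^{-K}$.

\emph{Step 1: a centered truncation.} The coordinate $v_0=Y(\bone)$ of $v=v(Y)$ has mean zero, variance in $[1/2,1]$ and fourth moment at most $4$. By H\"older's inequality, $\EE v_0^+=\EE v_0^-\ge1/12$. The event $B=\{|v|\le24\sqrt L\}$ fails with probability at most $24^{-2}$. Hence $\mu_\pm:=\EE v_0^\pm1_B\in[1/24,1]$.

Let $Q$ be the probability measure whose density with respect to the law of $Y$ is proportional to
\[
1_B\,(\mu_-1_{v_0>0}+\mu_+1_{v_0\le0}).
\]
This density is at most $25$, and $\EE_Qv_0=0$. Consider another coordinate $c_{\bk,\bs}$, and choose $i$ with $k_i\ge1$. Flipping the $k_i$th binary digit of $y_i$ permutes the grid cells, over which the increments of $Y(1,\cdot)$ are i.i.d. This permutation preserves $|v|$ and $v_0$, and changes the sign of $c_{\bk,\bs}$. Therefore $\EE_Qv=0$.

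\emph{Step 2: a pool of candidates.} Let $Y_{p,a}$, $p\in[n]$, $a\in[2^m]$, be independent with law $Q$. Put $\bar v_p=2^{-m}\sum_av(Y_{p,a})$. For a strip $\Sigma=\{\by:s2^{-K}\le y_i\le(s+1)2^{-K}\}$ set
\[
\osc_\Sigma Y:=\sup_{\by\in\Sigma}|Y(1,\by)-Y(1,\by^*)|,
\]
where $\by^*$ is $\by$ with $y_i$ replaced by $s2^{-K}$. With probability at least $1/2$,
\begin{equation}\label{pool}
\max_{p,a}\sup|Y_{p,a}|+\max_\Sigma\sum_{p,a}\osc_\Sigma Y_{p,a}\ll\log n,\qquad
\max_p\Big|\sum_{i\le p}\bar v_i\Big|\ll\sqrt L.
\end{equation}
Indeed, Lemma \ref{lem:max} gives $\EE_Q\exp(\sup|Y|)\ll1$ and $\EE_Q\exp(\osc_\Sigma Y)\le1+C2^{-K/2}$. Since $n2^m\le2^{K/2}$, the first estimate follows from Markov's inequality and a union bound. The second follows from $\EE_Qv=0$, $n2^{-m}\le1$ and Doob's inequality.

Fix a pool satisfying \eqref{pool}. For a selection $\ba\in[2^m]^n$, let $X_\ba$ be the concatenation of the $Y_{p,a_p}$, and put $S_p=\sum_{i\le p}v(Y_{i,a_i})$. If $\bar\by$ denotes $\by$ rounded down to the grid, then
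\begin{equation}\label{discr}
\big|X_\ba(t,\by)-\langle S_{\lfloor nt\rfloor},\varphi(\bar\by)\rangle\big|\ll\log n .
\end{equation}

\emph{Step 3: successive halving.} A family of $2^j$ vectors of norm at most $24\sqrt L$, with mean $\bar v$, can be split into two halves with means $\bar v\pm u$, where $|u|\ll2^{-j/2}\sqrt L$. To see this, pair the vectors, split each pair at random, and compute $\EE|u|^2$.

For each $p$, halve the $2^m$ candidates repeatedly in this way. A candidate is then encoded by signs $\eta_{p,m},\dots,\eta_{p,1}$, and
\[
v(Y_{p,a_p})=\bar v_p+\sum_{j=1}^m\eta_{p,j}u_{p,j},\qquad|u_{p,j}|\ll2^{-j/2}\sqrt L .
\]
Here $u_{p,j}$ depends only on the signs $\eta_{p,j'}$ with $j'>j$.

We choose the signs at random, in the order $j=m,\dots,1$. At stage $j$, cut $[n]$ into $n_j\le n2^{-j/4}+1$ consecutive blocks of length at most $\lceil2^{j/4}\rceil$. Draw independent uniform signs $\eta'_p$. The sum of the $\eta'_pu_{p,j}$ over a block, or over any part of a block, has norm $\ll2^{-j/4}\sqrt L$. Apply Lemma \ref{lem:KRR} to the block sums, and let $\eta_{p,j}$ be $\eta'_p$ times the sign given to its block.

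Each value of $(\eta_{p,j})_{p\in[n]}$ has conditional probability at most $2^{n_j-n}$. Since $\sum n_j\le7n$, each selection has probability at most $2^{7n-mn}$. Also, by \eqref{pool} and the triangle inequality,
\[
\|\langle S_p,\varphi(\bar\by)\rangle\|_{\rm sg}\ll L+\sum_j2^{-j/4}L\ll(\log n)^{d-1}
\]
for all $p$ and $\bar\by$. For $q<\infty$ we integrate the $q$th moments. For $q=\infty$ we take the maximum over the at most $n^C$ pairs $(p,\bar\by)$, which costs a factor $C\sqrt{\log n}$. In both cases \eqref{discr} shows that $\|X_\ba\|_q\ll(\log n)^\beta$ with probability at least $1/2$.

So this bound holds for at least a fraction $2^{-7n-1}$ of all selections. A uniform selection from a random pool has law $Q^n$. The event in \eqref{goal} therefore has $Q^n$-probability at least $2^{-7n-2}$, and probability at least $25^{-n}2^{-7n-2}$.
\end{proof}

\subsection{Inverse theorem}

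\begin{theorem}\label{thm:inverse}
Let $1<q\le\infty$. There are $c>0$ and $n_0$ such that, for every L\'evy sheet, every $g\in L_q$ and every $\delta>0$ with $H(\delta)\ge n_0$,
\[
\PP\big(\|X-g\|_q\le c\,\delta(\log H(\delta))^\beta\big)\le e^{-cH(\delta)}.
\]
\end{theorem}

We first construct a test function that correlates with the sheet on average. Two further lemmas turn this into an exponential estimate. From now on $\langle\cdot,\cdot\rangle$ denotes the integral pairing on $\II^d$.

\begin{lemma}\label{lem:test}
Let $n$ be sufficiently large, and let finitely many $\tau_i\in(0,1]$ satisfy $n\le\sum\tau_i^2\le3n$. Let $\bx_i$ be uniform points of $\II^d$ and $\eta_i$ uniform signs, all independent. There is a random function $f$ such that the variables $v_i:=\tau_i\eta_i\langle\chi_{\bx_i},f\rangle$ satisfy, with $\ell=(\log n)^\beta$,
\[
\|f\|_{q'}\ll1,\qquad\EE\sum_iv_i\gg\ell,\qquad\EE\sum_iv_i^2\ll\frac{\ell^2}n,\qquad\EE\Big(\sum_iv_i\Big)^2\ll\ell^2.
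\]
\end{lemma}

\begin{proof}
\emph{Step 1: parameters.} Write $\bx_i=(t_i,\by_i)$, and take $a,r$ from Lemma \ref{lem:factor}. Let $m$ be the largest integer such that $\lambda:=n2^{-m}\ge B(\log n)^{d-1}$, where the constant $B$ is fixed below. Put $T=\lfloor m/4\rfloor$ and
\[
m_k=m-2k,\qquad\varrho_k=n4^{-k},\qquad0\le k<T.
\]
Then $m/2\le m_k\le m$ and $\varrho_k2^{-m_k}=\lambda$.

An interval of \emph{level} $k$ is a dyadic interval $I$ of length $4^{-k}$. Call it \emph{proper} if the points with $t_i\in I$ satisfy \eqref{design} with $m_k,\varrho_k$ in place of $m,\varrho$. Let $\phi(\by)$ be the vector of the $L_2$-normalized Haar functions spanning ${\mathcal H}_{m_k+r}$. Then
\[
|\phi(\by)|^2=\dim{\mathcal H}_{m_k+r}\ll2^{m_k}m^{d-2}.
\]
Apply Lemma \ref{lem:chernoff} to the matrices $\tau_i^21_I(t_i)\phi(\by_i)\phi(\by_i)^{\top}$. Here $\mu\in[\varrho_k,3\varrho_k]$, $\mu/R\gg B\log n$ and $N\ll n$. We can therefore fix $B\ge1$ so that each $I$ is proper with probability at least $1/2$.

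Put $\Gamma^2=\lambda m^{d-2}$ and $\kappa_0=2^{1/(2a)}-1$. Let $\kappa=\kappa_0$ if $q=\infty$, and $\kappa=\kappa_0T^{-1/2}$ if $q<\infty$. Since $T\asymp m\asymp\log n$ and $\lambda\asymp m^{d-1}$,
\begin{equation}\label{param}
\kappa T\Gamma\asymp\kappa\sqrt T\lambda\asymp\ell .
\end{equation}

\emph{Step 2: construction.} Let $\Ff_k$ be generated by all $\eta_i$, all $\by_i$, and the first $k$ digits of all $t_i$ in base $4$. For an interval $I$ we use three functions supported on $I$:
\begin{itemize}
\item $h_I$ equals $1$ on the left half and $-1$ on the right half;
\item $\varphi_I(t)=|I|^{-1}\int_0^th_I$ is the corresponding B-spline;
\item $e_I$ equals $1$ on the two middle quarters and $-1$ on the two outer quarters.
\end{itemize}
The mean of $\varphi_I$ over each quarter equals the value of $\frac14+\frac18e_I$ there.

We define $\Ff_k$-measurable weights $w_I$ for the intervals $I$ of level $k$, starting from $w_{(0,1]}=1$. Given $\Ff_k$, the signs $\omega_i=\eta_ie_I(t_i)$, $t_i\in I$, are independent and uniform. If $I$ is proper, let $\psi_I$ be the function $\psi_\omega$ of Lemma \ref{lem:factor} for $m_k$, $\varrho_k$, $w_I$ and these points. Otherwise let $\psi_I=0$. The function
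\[
W_{k+1}(t,\by):=w_I(\by)\big(1-\kappa h_I(t)\psi_I(\by)\big),\qquad t\in I,
\]
does not depend on $t$ on each quarter $I'$ of $I$. We call it $w_{I'}$ there.

We check inductively that Lemma \ref{lem:factor} applies. By (a), $w_I$ is a weight. Let $J$ be a dyadic box with $|J|=2^{-l}$. Again by (a), the steps $k'$ with $m_{k'}\ge l$ do not change the mass of $J$. Each other step multiplies it by at most $1+\kappa$. Hence
\[
w_I(J)\le(1+\kappa)^{(l-m_k)_+}2^{-l}\le2\cdot2^{(l-m_k-a)_+/2}\,2^{-l},
\]
so $w_I$ is $(m_k+a)$-regular.

Set
\[
f:=W_T-1=-\kappa\sum_{k<T}\ \sum_{|I|=4^{-k}}h_I(t)\psi_I(\by)w_I(\by).
\]
As $W_T$ is a probability density, $\|f\|_1\le2$. For $q<\infty$, averaging over the two halves of each $I$ gives $\int W_{k+1}^{q'}\le(1+C\kappa^2)\int W_k^{q'}$, where $W_0=1$. Thus $\|f\|_{q'}\ll1$ in both cases.

\emph{Step 3: the mean.} Since $-\int_{t_i}^1h_I=|I|\varphi_I(t_i)$, we have $v_i=\kappa\sum_{k<T}v_{i,k}$, where
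\[
v_{i,k}=4^{-k}\tau_i\eta_i\varphi_I(t_i)U_{i,k},\qquad U_{i,k}=\langle\chi_{\by_i},\psi_I\rangle_{w_I},
\]
and $I$ is the interval of level $k$ containing $t_i$. The variable $U_{i,k}$ is $\Ff_{k+1}$-measurable and odd in $\omega$. Therefore
\[
p_{i,k}:=\EE(v_{i,k}\mid\Ff_k)=\tfrac18\,4^{-k}\tau_i\,\EE(\omega_iU_{i,k}\mid\Ff_k).
\]
Each of the $4^k$ intervals is proper with probability at least $1/2$, so (b) gives $\EE\sum_ip_{i,k}\gg\Gamma$. By \eqref{param}, $\EE\sum v_i\gg\ell$.

\emph{Step 4: the second moments.} We have $\tau_i\le1$, and $\sum_{t_i\in I}\tau_i^2\le6\varrho_k$ for proper $I$. Hence (d) gives
\begin{equation}\label{pred}
\sum_ip_{i,k}^2\ll4^{-k}2^{-m_k}m^{d-2}=\frac{\Gamma^2}n,\qquad\Big|\sum_ip_{i,k}\Big|\ll\Gamma .
\end{equation}
Decompose $v_{i,k}-p_{i,k}=\sum_{l\ge0}\xi_{i,k,l}$, where
\[
\xi_{i,k,l}=\EE(v_{i,k}\mid\Ff_{k+l+1})-\EE(v_{i,k}\mid\Ff_{k+l}).
\]
The function $\varphi_I$ is bounded by $1$, and it varies by at most $4^{-l}$ on an interval of level $k+l$. So (c) yields
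\[
\EE\sum_i\xi_{i,k,l}^2\le16^{-l-k}\,\EE\sum_i\tau_i^2U_{i,k}^2\ll16^{-l}4^{-k}\varrho_k2^{-2m_k}=16^{-l}\frac{\lambda^2}n .
\]
For fixed $i$ and $l$, the variables $\xi_{i,k,l}$, $k<T$, are orthogonal. Summing over $l$ by the triangle inequality and using \eqref{pred} and \eqref{param}, we get
\[
\Big(\EE\sum_iv_i^2\Big)^{1/2}\ll\frac{\kappa T\Gamma+\kappa\sqrt T\lambda}{\sqrt n}\ll\frac\ell{\sqrt n}.
\]

For the last estimate, let $I$ have level $k$ and put $Z_I=\sum_{t_i\in I}v_{i,k}$. By (a), $Z_I=4^{-k}\langle F_I,\psi_I\rangle_{w_I}$, where
\[
F_I=\sum_i\tau_i\eta_i\varphi_I(t_i)\big(\chi_{\by_i}-R_{m_k}(\chi_{\by_i})\big).
\]
Independence of the $\eta_i$ and \eqref{rem} with $w=1$ give $\EE\|F_I\|_2^2\ll\Gamma^2$. Since $w_I\le2^k$, it follows that $\EE Z_I^2\ll8^{-k}\Gamma^2$. Given $\Ff_k$, the $Z_I$ of level $k$ are independent, because they depend on the digits of disjoint groups of points. Hence
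\[
\EE\Big(\sum_i(v_{i,k}-p_{i,k})\Big)^2\le\sum_{|I|=4^{-k}}\EE Z_I^2\ll\Gamma^2.
\]
Together with \eqref{pred}, this gives $\EE(\sum_iv_i)^2\ll(\kappa T\Gamma)^2\ll\ell^2$.
\end{proof}

In the next lemma the multipliers $z_p$ have no upper bound. This is what allows arbitrary large jumps.

\begin{lemma}\label{lem:signs}
Let $\eta$ be uniform on $\{-1,1\}^n$, and let $f_\eta$ satisfy $\|f_\eta\|_{q'}\le1$ and $\EE f_\eta=0$. Let $g,u_1,\dots,u_n\in L_q$ and $z_1,\dots,z_n\ge1$. If $\PP(\|\sum z_p\eta_pu_p-g\|_q\le\rho)\ge e^{-\Delta}$, then
\[
\rho\ge\EE\sum_p\eta_p\langle u_p,f_\eta\rangle-\Big(8\Delta\,\EE\sum_p\langle u_p,f_\eta\rangle^2\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Assume $z_1\ge\dots\ge z_n$. Let $\eta'$ be uniform on the set of sign vectors for which the norm is at most $\rho$. Put $\theta_p=\EE(\eta_p'\mid\eta_1',\dots,\eta_{p-1}')$. The chain rule for entropy and Pinsker's inequality give $\sum\EE\theta_p^2\le2\Delta$. Define
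\[
r_p:=\EE\,\eta_p\langle u_p,f_\eta\rangle-2\big(\EE\theta_p^2\cdot\EE\langle u_p,f_\eta\rangle^2\big)^{1/2}.
\]
By the Cauchy--Schwarz inequality, it suffices to show that $\rho\ge\sum r_p$.

Fix $j\in[n+1]$ and couple $\eta'$ with $\eta$ as follows. Draw $\eta_1',\dots,\eta_{j-1}'$ independently of $\eta$. For $p=j,\dots,n$ in turn, use fresh randomness to set $\eta_p'=\operatorname{sign}\theta_p$ with probability $|\theta_p|$, and $\eta_p'=\eta_p$ otherwise. Since $\eta_p$ is independent of $\eta_1',\dots,\eta_{p-1}'$, the vector $\eta'$ has the required law.

For $p\ge j$, the conditional mean of $\eta_p'$ given $\eta$ and $\eta_1',\dots,\eta_{p-1}'$ differs from $\eta_p$ by at most $2|\theta_p|$. So $\EE\,\eta_p'\langle u_p,f_\eta\rangle\ge r_p$. For $p<j$ this expectation is zero, and so is $\EE\langle g,f_\eta\rangle$. Hence
\[
\rho\ge\EE\Big\langle\sum_pz_p\eta_p'u_p-g,\,f_\eta\Big\rangle\ge\sum_{p\ge j}z_pr_p .
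\]
Choose $j$ to maximize $\sum_{p\ge j}r_p$. Then all partial sums $r_j+\dots+r_{j'}$ are nonnegative. Summation by parts gives $\sum_{p\ge j}z_pr_p\ge\sum_{p\ge j}r_p\ge\sum_pr_p$.
\end{proof}

\begin{lemma}\label{lem:amplify}
Let $Y_1,\dots,Y_n$ be independent symmetric random functions on $\II^d$ with bounded paths. Let $\ell>0$ and $A\ge1$. Suppose that a random function $f$ with $\|f\|_{q'}\le1$ satisfies
\[
\EE\sum_p\langle Y_p,f\rangle\ge\ell,\qquad\EE\sum_p\langle Y_p,f\rangle^2\le A^2\ell^2/n .
\]
Then for all $z_1,\dots,z_n\ge1$ and $g\in L_q$,
\[
\PP\Big(\Big\|\sum_pz_pY_p-g\Big\|_q\le\ell/2\Big)\le\exp\big(-n/(8A)^4\big).
\]
\end{lemma}

\begin{proof}
We regard the $Y_p$ as random elements of $L_1$. Taking a conditional expectation, we may assume that $f=f(Y)$ is a function of $Y=(Y_p)$. Replacing it by $(f(Y)-f(-Y))/2$, we may assume that it is odd. Both operations preserve the hypotheses.

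Let $\eta$ be a uniform sign vector independent of $Y$, so that $\eta Y=(\eta_pY_p)$ has the law of $Y$. Let $e^{-D}$ be the probability to be estimated; we may assume $D\le n$. Condition the pair $(Y,\eta)$ on the event $\|\sum z_p\eta_pY_p-g\|_q\le\ell/2$, and let $Y'$ have the resulting law of $Y$. Let $e^{-\Delta(y)}$ be the probability of this event given $Y=y$. By the chain rule,
\[
D=\Ent(\text{law of }Y'\mid\text{law of }Y)+\EE\Delta(Y').
\]
By Lemma \ref{lem:marton} we can couple $Y$ and $Y'$ so that $S=\{p:Y_p\ne Y_p'\}$ satisfies $\EE|S|\le(nD/2)^{1/2}$. Now take $\eta$ independent of $(Y,Y')$, and put $v_p=\eta_p\langle Y_p,f(\eta Y)\rangle$.

Fix $(Y,Y')$. Freeze the signs on $S$ so that the corresponding section of the event for $Y'$ has probability at least $e^{-\Delta(Y')}$. Absorb the frozen terms into $g$. Apply Lemma \ref{lem:signs} to the remaining terms, using as test function the average of $f(\eta Y)$ over the signs on $S$. It has mean zero because $f$ is odd. With Jensen's inequality we obtain
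\[
\frac\ell2\ge\EE_\eta\sum_{p\notin S}v_p-\Big(8\Delta(Y')\,\EE_\eta\sum_pv_p^2\Big)^{1/2}.
\]
Taking expectations and using the Cauchy--Schwarz inequality twice gives
\[
\frac\ell2\ge\ell-\frac{A\ell}{\sqrt n}\Big((nD/2)^{1/4}+(8D)^{1/2}\Big)\ge\ell-4A\ell\,(D/n)^{1/4}.
\]
Hence $D\ge n/(8A)^4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inverse}]
Let $\delta=1$. If $X'$ is an independent copy of $X$, then
\[
\PP(\|X-g\|_q\le\rho)^2\le\PP(\|X-X'\|_q\le2\rho),
\]
and passing to $X-X'$ doubles $H$. So we may assume that $X$ is symmetric. Put $n=\lfloor H(1)/12\rfloor$. At least one of the numbers $\nu(|z|>1)$, $\int_{|z|\le1}z^2\nu({\rm d}z)$ and $\sigma^2$ is at least $4n$. Since $g$ is arbitrary, it suffices to prove the bound $e^{-cn}$, at radius $c(\log n)^\beta$, for one independent summand of $X$.

\emph{Case 1: $\nu(|z|>1)\ge4n$.} Outside an event of probability $e^{-n/2}$, there are at least $n$ jumps larger than $1$ in absolute value. Given their number, list them as an i.i.d.\ sequence. Condition on their absolute values and on all but the first $n$ of them. What remains is $\sum_{p\le n}z_p\eta_p\chi_{\bx_p}$ with $z_p\ge1$. Lemma \ref{lem:test} with all $\tau_i=1$ gives a test function. After normalizing it, we apply Lemma \ref{lem:amplify} with $Y_p=\eta_p\chi_{\bx_p}$.

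\emph{Case 2: $\int_{|z|\le1}z^2\nu({\rm d}z)\ge4n$.} Choose a finite symmetric measure $\nu_1\le\nu$ on $[-1,1]$ with $\int z^2\nu_1({\rm d}z)=2n$. The compound Poisson sheet $\sum\tau_i\eta_i\chi_{\bx_i}$ with L\'evy measure $\nu_1$ is an independent summand of $X$. The sum $\sum\tau_i^2$ has mean $2n$ and variance at most $2n$, so it lies in $[n,3n]$ with probability at least $1/2$. On this event take $f$ from Lemma \ref{lem:test}, conditionally on the $\tau_i$. Elsewhere put $f=0$.

Give each jump an independent uniform label in $[n]$, and let $Y_p$ be the sum of the terms with label $p$. The $Y_p$ are independent symmetric compound Poisson sheets. Since $f$ does not depend on the labels,
\[
\EE\sum_p\langle Y_p,f\rangle^2\le\EE\sum_iv_i^2+\frac1n\,\EE\Big(\sum_iv_i\Big)^2\ll\frac{(\log n)^{2\beta}}n .
\]
Also $\EE\sum_p\langle Y_p,f\rangle\gg(\log n)^\beta$. Lemma \ref{lem:amplify} with $z_p=1$ gives the bound.

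\emph{Case 3: $\sigma^2\ge4n$.} By Anderson's inequality it suffices to treat $g=0$ and the Brownian sheet of variance $2n$. Consider the compound Poisson sheets whose L\'evy measure has mass $n\tau^{-2}$ at each of the points $\pm\tau$. As $\tau\to0$, their $L_q$-norms converge in law to that of this Brownian sheet, by the multiparameter invariance principle \cite{BW}. The bound obtained for them in Case 2 is uniform in $\tau$, so it passes to the limit for open balls. Decreasing $c$ completes the proof.
\end{proof}

\section{Small deviations}\label{sec:sd}

\begin{theorem}\label{thm:main}
Let $1<q\le\infty$. There is $n_1=n_1(d,q)$ such that \eqref{main} holds for every L\'evy sheet and every $\eps>0$ with $H(\eps)\ge n_1$. If $X$ is symmetric, then under the same condition
\[
-\log\PP(\|X\|_q\le\eps)\asymp H\big(\eps(\log H(\eps))^{-\beta}\big).
\]
\end{theorem}

\begin{proof}
The function $H(\delta)$ is nonincreasing, and $\delta^2H(\delta)$ is nondecreasing. Put $\delta_0=\eps(\log H(\eps))^{-\beta}$ and $\delta=\theta\delta_0$ with a constant $\theta>0$. Then $H(\delta)\asymp H(\delta_0)$. For large $n_1$ we have $\delta\le\eps$ and
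\[
H(\eps)\le H(\delta)\le(\eps/\delta)^2H(\eps)\le H(\eps)^2.
\]
Hence $\theta\eps\le\delta(\log H(\delta))^\beta\le2^\beta\theta\eps$. Apply Theorem \ref{thm:direct} with $\theta=2^{-\beta}/C$, and Theorem \ref{thm:inverse} with $\theta=1/c$. For symmetric $X$ we have $b_\delta=0$.
\end{proof}

\begin{theorem}\label{thm:stable}
Let $1<q\le\infty$ and $0<\alpha<2$. Let $X$ be a strictly $\alpha$-stable sheet such that $X(\bone)$ takes both signs with positive probability. Then \eqref{stable} holds, with constants depending also on the law of $X$.
\end{theorem}

\begin{proof}
Here $\sigma=0$, the measure $\nu$ has density $c_\pm|z|^{-1-\alpha}$ on $\{\pm z>0\}$, and $H(\delta)=H(1)\delta^{-\alpha}$. The lower bound in \eqref{stable} follows from \eqref{main}.

For the upper bound, put
\[
\Lambda(u)=bu+\int_{|z|\le1}(e^{uz}-1-uz)\,\nu({\rm d}z).
\]
By hypothesis $\nu\ne0$, and either $\alpha\ge1$ or both $c_\pm$ are positive. In each case $\Lambda'(u)\to\pm\infty$ as $u\to\pm\infty$. Fix $u$ with $\Lambda'(u)=0$.

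Let $N=\delta^{-\alpha}$ be large. By strict stability, $X/\delta$ has triplet $(Nb,0,N\nu)$. Let $Z$ be $X/\delta$ with the jumps outside $[-1,1]$ removed. The event $Z=X/\delta$ is independent of $Z$ and has probability $e^{-N\nu(|z|>1)}$.

Let $\widetilde\PP$ be the measure with density $\exp(uZ(\bone)-N\Lambda(u))$. Under $\widetilde\PP$, the field $Z$ is a centered L\'evy sheet with jumps in $[-1,1]$ and variance $N\Lambda''(u)$. By Theorem \ref{thm:direct}, the event $E=\{\|Z\|_q\le C(\log N)^\beta\}$ satisfies $\widetilde\PP(E)\ge e^{-CN}$. The Cauchy--Schwarz inequality gives
\[
\widetilde\PP(E)^2\le\PP(E)\exp\big(N\Lambda(2u)-2N\Lambda(u)\big).
\]
Therefore $\PP(\|X\|_q\le C\delta(\log N)^\beta)\ge e^{-C'N}$. It remains to take $\delta=c\,\eps(\log1/\eps)^{-\beta}$ with $c$ small.
\end{proof}

\begin{corollary}\label{cor:emp}
Let $\bx_1,\bx_2,\dots$ be independent uniform points of $\II^d$, and put $E_N=\sum_{i\le N}\chi_{\bx_i}-N\Pi$. There are $C,c>0$ such that
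\[
-\log\PP(\|E_N\|_\infty\le\eps)\asymp\frac N{\eps^2}\Big(\log\frac N{\eps^2}\Big)^{2d-1}
\]
whenever $N\ge2$ and $C(\log N)^{d-1/2}\le\eps\le c\sqrt N$.
\end{corollary}

\begin{proof}
Let $M$ be an independent Poisson variable of mean $N$, and let $X=\sum_{i\le M}\chi_{\bx_i}-N\Pi$. For $\delta\ge1$ this L\'evy sheet has $b_\delta=0$ and $H(\delta)=N/\delta^2$. In the stated range, the proof of Theorem \ref{thm:main} uses only $\delta\ge1$. So the asserted order holds for $X$ at the radii $\eps/2$ and $2\eps$.

Almost surely $\|X-E_N\|_\infty=|M-N|\le\|X\|_\infty$. Hence
\[
\PP(\|X\|_\infty\le\eps/2)\le\PP(\|E_N\|_\infty\le\eps)\le\frac{\PP(\|X\|_\infty\le2\eps)}{\PP(|M-N|\le\eps)}.
\]
The denominator is $\gg\eps/\sqrt N$. For small $c$ its logarithm is negligible compared with $N/\eps^2$.
\end{proof}

\medskip\noindent
{\bf Final remarks.} We determine orders only, not exact constants, and the inverse theorem does not cover $q=1$. For asymmetric sheets the supremum over $g$ in \eqref{main} cannot always be replaced by $g=0$. For instance, a compensated Poisson sheet lies in a sufficiently small uniform ball about the origin with probability zero. Theorem \ref{thm:direct} shows, however, that a multiple of $\Pi$ is always an asymptotically optimal center.

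\begin{thebibliography}{99}
\bibitem{AD} F. Aurzada and S. Dereich, Small deviations of general L\'evy processes, Ann. Probab. 37 (2009).
\bibitem{ALL} F. Aurzada, M. Lifshits and W. Linde, Small deviations of stable processes and entropy of the associated random operators, Bernoulli 15 (2009).
\bibitem{Ba} W. Banaszczyk, On series of signed vectors and their rearrangements, Random Structures Algorithms 40 (2012).
\bibitem{BW} P. J. Bickel and M. J. Wichura, Convergence criteria for multiparameter stochastic processes and some applications, Ann. Math. Statist. 42 (1971).
\bibitem{BLV} D. Bilyk, M. T. Lacey and A. Vagharshakyan, On the small ball inequality in all dimensions, J. Funct. Anal. 254 (2008).
\bibitem{BNU} D. Bilyk, S. Neumayer and T. Ullrich, The small ball problem for the Brownian sheet: sharp bounds via entropy numbers in $L_\infty$, arXiv:2611.09495 (2026).
\bibitem{BLM} S. Boucheron, G. Lugosi and P. Massart, Concentration Inequalities, Oxford University Press, 2013.
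\bibitem{Cs} E. Cs\'aki, On small values of the square integral of a multiparameter Wiener process, in: Statistics and Probability (Visegr\'ad, 1982), Reidel, 1984.
\bibitem{Du} Dinh D\~ung, B-spline quasi-interpolation sampling representation and sampling recovery in Sobolev spaces of mixed smoothness, arXiv preprint (2016).
\bibitem{DKLL} T. Dunker, T. K\"uhn, M. Lifshits and W. Linde, Metric entropy of integration operators and small ball probabilities for the Brownian sheet, J. Approx. Theory 101 (1999).
\bibitem{Ha} G. Hal\'asz, On Roth's method in the theory of irregularities of point distributions, in: Recent Progress in Analytic Number Theory, Vol. 2, Academic Press, 1981.
\bibitem{Kh} D. Khoshnevisan, Multiparameter Processes, Springer, 2002.
\bibitem{KRR} J. Kulkarni, V. Reis and T. Rothvoss, Optimal online discrepancy minimization, Proc. 56th ACM Symposium on Theory of Computing, 2024.
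\bibitem{LL} W. V. Li and W. Linde, Small deviations of stable processes via metric entropy, J. Theoret. Probab. 17 (2004).
\bibitem{Ma86} K. Marton, A simple proof of the blowing-up lemma, IEEE Trans. Inform. Theory 32 (1986).
\bibitem{Ma96} K. Marton, A measure concentration inequality for contracting Markov chains, Geom. Funct. Anal. 6 (1996).
\bibitem{Mo} A. A. Mogul'skii, Small deviations in a space of trajectories, Theory Probab. Appl. 19 (1974).
\bibitem{Ni} A. Nikolov, Tighter bounds for the discrepancy of boxes and polytopes, Mathematika 63 (2017).
\bibitem{Ta} M. Talagrand, The small ball problem for the Brownian sheet, Ann. Probab. 22 (1994).
\bibitem{Te} V. N. Temlyakov, An inequality for trigonometric polynomials and its application for estimating the entropy numbers, J. Complexity 11 (1995).
\bibitem{Tr} J. A. Tropp, User-friendly tail bounds for sums of random matrices, Found. Comput. Math. 12 (2012).
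\end{thebibliography}
\end{document}
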